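# The Steinberg Hopf algebras of the integers are cofree modulo one class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ash, Miller and Patzt proved that $\bigoplus_{n,k}H_k(\mathrm{GL}_n\mathbb Z;\mathrm{St}_n)$ and its determinant twist are commutative Hopf algebras. We give presentations of the two dual Hopf algebras, with all relations explicit. Each Steinberg Hopf algebra becomes a shuffle Hopf algebra after dividing by one class. In particular, the weight zero compactly supported cohomology of $\bigsqcup_g\mathcal A_g$ is a free associative algebra. We deduce the injectivity conjecture of Brown–Chan–Galatius–Payne and answer a question of Brown–Hu–Panzer.

## 1. Introduction

Let $\Gamma_n=\mathrm{GL}_n(\mathbb Z)$. Let $\chi$ be either the trivial character or the sign of the determinant; we write $\chi=1$ or $\chi=\det$. Coefficients are real unless stated otherwise. Put
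$$H^\chi=\bigoplus_{n,k\ge0}H_k(\Gamma_n;\mathrm{St}_n(\mathbb Q)\otimes\chi).$$
The $(n,k)$ summand has *rank* $n$ and *degree* $n+k$. Signs are governed by the degree. Each rank is finite-dimensional, and by Borel–Serre duality $H^1$ and $H^{\det}$ together comprise the cohomology of all the groups $\mathrm{SL}_n(\mathbb Z)$.

Let $A^\chi$ be the bigraded dual of $H^\chi$. We write $W[-1]$ for $W$ with degrees raised by one, $T(W)$ for the tensor algebra, and $\mathbb L(W)$ for the free graded Lie algebra.

### 1.1. Invariant forms

Let $X_n$ be the space of positive definite symmetric $n\times n$ matrices $Q$ modulo scalars, with the action $Q\mapsto gQg^{\mathsf T}$. Let $I_n=I_n^\chi$ be the space of forms $\omega$ on $X_n$ with $g^*\omega=\chi(g)\omega$ for all $g\in\mathrm{GL}_n(\mathbb R)$. These forms are closed. Put
$$\omega^{4k+1}=\operatorname{tr}(Q^{-1}dQ)^{4k+1},\qquad \phi_n=\frac{\operatorname{Pf}(dQ\,Q^{-1}dQ)}{\sqrt{\det Q}},$$
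with $\phi_n=0$ for odd $n$. For a finite set $S$ of positive integers, let $\omega^S=\bigwedge_{k\in S}\omega^{4k+1}$. We use two classical facts [Bo, Br, BHP].

* **(I1)** The forms $\omega^S$ with $2k+1\le n$ for all $k\in S$ are a basis of $I_n^1$. The other $\omega^S$ vanish on $X_n$. For even $n$, multiplication by $\phi_n$ is an isomorphism $I_n^1\to I_n^{\det}$. For odd $n$, $I_n^{\det}=0$.
* **(I2)** On block diagonal matrices $Q'\oplus Q''$ with blocks of sizes $a,b$, we have $\omega^{4k+1}=\omega^{4k+1}(Q')+\omega^{4k+1}(Q'')$ and $\phi_{a+b}=\phi_a(Q')\wedge\phi_b(Q'')$.

Restriction to block diagonal matrices therefore gives maps $\Delta_{a,b}:I_{a+b}\to I_a\otimes I_b$. They make $I=\mathbb R\oplus\bigoplus_{n\ge1}I_n$ a coalgebra.

Set $n_0=1$ if $\chi=1$ and $n_0=2$ if $\chi=\det$. The space $\Omega^\chi\subset I$ of forms of *compact type* has one basis element for each nonempty $S$. This element is $\omega^S$ if $\chi=1$ and $\phi_n\wedge\omega^S$ if $\chi=\det$, taken in rank $n=2\max S+n_0$. Thus $\Omega^\chi$ has dimension $2^{k-1}$ in rank $2k+n_0$. Integration of these forms gives a map $\Omega^\chi[-1]\to A^\chi$, recalled in §3.

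The rank $n_0$ part of $H^\chi$ is a line, spanned by the class $t_{n_0}$ of [AMP]. Its dual is spanned by the class $\varepsilon$ of $1\in I_1^1$ or of $\phi_2\in I_2^{\det}$. The class $\varepsilon$ has odd degree.

### 1.2. Previous results

Ash–Miller–Patzt [AMP] proved that $H^1$ and $H^{\det}$ are commutative Hopf algebras, hence free commutative algebras. Brown–Chan–Galatius–Payne [BCGP] independently constructed a Hopf structure on $H^1$, and Pal–Payne [PP] proved that the two structures coincide.

In [BCGP], $W_0H_c^*(\mathcal A)=\bigoplus_gW_0H^*_c(\mathcal A_g)$ is made a Hopf algebra by identifying it with the dual of $H^1/(t_1)$. Building on [Br], the authors embed $\Omega^1[-1]$ in its primitives. They conjecture that
$$T(\Omega^1[-1])\longrightarrow W_0H_c^*(\mathcal A;\mathbb R)\quad\text{is injective.}\tag{1}$$

The strongest result I know towards (1) is due to Brown–Panzer–Portner [BPP, Theorem 1] and Patzt–Willwacher [PW]. It gives freeness on one generator in each odd rank at least $3$. In the formulation of [PW], $H^1\otimes\mathbb C$ surjects onto the tensor product of $\Lambda[t_1]$ with a shuffle algebra on letters $s_3,s_5,\dots$.

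For $\chi=\det$, Brown–Hu–Panzer [BHP, §1.1.2] showed that the compact type classes are primitive and embedded their symmetric algebra in $A^{\det}$. They asked whether these classes have any nonzero Lie bracket.

On the additive side, Franke [F2] computed the summand of the cohomology of $\mathrm{SL}_n(\mathbb Z)$ with trivial Hecke eigenvalues. Deng [De] uses that computation in his recent preprint proving the Church–Farb–Putman vanishing conjecture.

### 1.3. New results

Fix a prime $p$. Call a character of the spherical Hecke algebra of $\mathrm{GL}_n(\mathbb Q_p)$ *split* if, for some $0<a<n$, some $a$ of its Satake parameters have product $p^{a(n-a)/2}$. For $n\ge2$, let
$$V_n^\chi\subset H_c^*(\Gamma_n\backslash X_n;\chi)$$
be the real form of the sum of the generalized eigenspaces of the nonsplit characters. Put $V^\chi=\bigoplus_{n\ge2}V_n^\chi$. The rank $n$ part of $A^\chi$ is $H_c^*(\Gamma_n\backslash X_n;\chi)[-1]$, so $V^\chi[-1]\subset A^\chi$.

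**Theorem A.** *For both characters $\chi$, the algebra $A^\chi$ is generated by $\varepsilon$, $\Omega^\chi[-1]$ and $V^\chi[-1]$, subject only to the relations*
$$\varepsilon^2=0,\qquad[\varepsilon,\omega]=0\quad(\omega\in\Omega^\chi[-1]).$$
*As a Hopf algebra, $A^\chi$ is isomorphic to the enveloping algebra of the free product*
$$\big(\mathbb R\varepsilon\times\mathbb L(\Omega^\chi[-1])\big)\ *\ \mathbb L(V^\chi[-1]).$$

**Corollary B.**

1. *Over $\mathbb Q$, the quotients $H^1/(t_1)$ and $H^{\det}/(t_2)$ are shuffle Hopf algebras. In particular, $W_0H_c^*(\mathcal A;\mathbb Q)$ is a free associative algebra, and its Lie algebra of primitives is free.*
2. *Conjecture (1) holds.*
3. *The Pfaffian classes $\Omega^{\det}[-1]$ freely generate a free Lie algebra in $A^{\det}$.*

Theorem A concerns the entire Hopf algebras, including all cuspidal and Eisenstein classes. It does not compute $\dim V_n^\chi$ in general. In §6 we show that $V_n^\chi=0$ for $n\le11$ and compute its Euler characteristic for every $n$.

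### 1.4. Method

We identify the cobar construction of the sharbly coalgebra with chains on the reductive Borel–Serre compactifications. The main step is Proposition 4.4: the cohomology of each compactification is spanned by invariant forms and compactly supported forms. The reason is that Hecke eigenvalues coming from the boundary cannot decay, whereas equidistribution forces decay on a complement of the invariant forms. It follows that the cobar construction is formal, and the rest is algebra.

Several ideas are borrowed. The Stokes formula in §3 is modelled on Brown's canonical integrals [Br]. A Koszul duality with reductive Borel–Serre compactifications is suggested in the introduction of [BCGP], with reference to work of Yuan and Jansen. The cobar complex of $I$ is a version of Franke's complex of compact duals [F2], and I claim no novelty for the Betti numbers it yields. The $L^q$ comparison is Zucker's [Z].

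From now on $\chi$ is fixed and usually omitted.

## 2. Forms on the Borel–Serre bordification

### 2.1. Coordinates

We recall the constructions of [BS]; see also [Z, §1]. Write
$$Q=u\operatorname{diag}(a_1^2,\dots,a_n^2)u^{\mathsf T},\qquad y_i=a_{i+1}/a_i,$$
with $u$ upper unitriangular and $a_i>0$. The bordification $\overline X_n$ is a manifold with corners. It has one chart $(u,y)$, with $y\in[0,\infty)^{n-1}$, for each ordered basis of $\mathbb Q^n$. The group $\mathrm{GL}_n(\mathbb Q)$ acts smoothly, and $\Gamma_n$ acts properly and cocompactly.

Let $F=(0=U_0\subsetneq\dots\subsetneq U_r=\mathbb Q^n)$ be a flag of *length* $r$. Its *cuts* are $\dim U_1,\dots,\dim U_{r-1}$. In a chart adapted to $F$, the closed face $\bar e(F)$ is given by $y_j=0$ for all cuts $j$. Let $e(F)$ be its interior. Let $N_F$ be the real unipotent radical of the stabilizer of $F$, and let $X_F$ be the product of the symmetric spaces of the $U_i/U_{i-1}$.

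Define $\pi_F$ by keeping the diagonal blocks of $u$ and the $y_i$ for which $i$ is not a cut. It maps $\bar e(F)$ onto $\overline X_F$, with the $N_F$-orbits as fibres. It also maps onto $X_F$ the open neighbourhood of $e(F)$ on which those $y_i$ are positive. These projections are equivariant and compatible with refinement of flags.

Let $\Gamma'\subset\Gamma_n$ be a neat principal congruence subgroup. Collapsing the $N_F$-orbits in each $e(F)$ gives a proper map from $\Gamma'\backslash\overline X_n$ onto the reductive Borel–Serre compactification $\widehat M$ of $M=\Gamma'\backslash X_n$. A point $\xi$ in the stratum of $F$ has a basis of neighbourhoods with preimages
$$W=(\Gamma'\cap N_F)\backslash N_F\times D\times[0,\eta)^{r-1}.\tag{2}$$
Here $D\subset X_F$ is a small ball, and the last coordinates are the $y_j$ at the cuts.

### 2.2. Three complexes

Call a smooth form $\omega$ on $\overline X_n$ *basic* if its pullback to every face $\bar e(F)$ is locally pulled back along $\pi_F$. The fibres are connected, so this pullback equals $\pi_F^*\omega_F$ for a unique form $\omega_F$ on $\overline X_F$. We call $\omega_F$ a *boundary value* of $\omega$.

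Call $\omega$ *special* if, for every $F$, it is pulled back along $\pi_F$ on a full neighbourhood of each point of $e(F)$; compare [GHM]. Special forms are basic. The two conditions define complexes of sheaves $\mathcal S\subset\mathcal C$ on $\widehat M$, of special and basic forms respectively.

Let $\mathrm{GL}_n(\mathbb Q)$ act on forms by $g\cdot\omega=\chi(g)(g^{-1})^*\omega$. Let $\mathcal S_n\subset\mathcal C_n$ be the complexes of special and basic forms fixed by $\Gamma_n$ under this action.

**Lemma 2.1.** *Both $\mathcal S$ and $\mathcal C$ are fine resolutions of the constant sheaf. Hence $\mathcal S_n\to\mathcal C_n$ is a quasi-isomorphism, and the cohomology is finite-dimensional.*

*Proof.* Let $\psi\ge0$ be a cutoff function on $[0,\eta)$ equal to $1$ near $0$. For $b\in C_c^\infty(D)$, the function $b\prod_j\psi(y_j)$ on (2) is special. Such functions give partitions of unity, so both complexes are fine.

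The fibre over $\xi$ is compact and connected. So the stalk $\mathcal S_\xi$ is the de Rham stalk of $X_F$ at $\xi$, which resolves $\mathbb R$.

For $\mathcal C$, multiply the last coordinates of (2) by $\tau\in[0,1]$. This homotopy preserves each face $\bar e(F')$ and covers a homotopy of its image under $\pi_{F'}$. Its homotopy operator therefore preserves basic forms. At $\tau=0$ it pulls $\omega$ back to $\pi_F^*\omega_F$. Now apply the Poincaré lemma on $D$.

The last assertion follows by taking global sections and then $\chi$-isotypic parts for $\Gamma_n/\Gamma'$. ∎

Let $G=\mathrm{SL}_n(\mathbb R)$ and let $o\in X_n$ be the base point. A form $\omega$ corresponds to the function $\Phi_\omega(g)=(g^*\omega)_o$ on $G$, with values in $\Lambda^*T_o^*X_n$.

**Lemma 2.2.** *If $\omega$ is special and $\Gamma'$-invariant, then $\Phi_\omega$ and each of its iterated right derivatives are bounded.*

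*Proof.* Cover $\Gamma'\backslash\overline X_n$ by finitely many sets (2) on which $\omega=\pi_F^*\beta$, with $\beta$ defined near the compact set $\overline D$. The function $\Phi_{\pi_F^*\beta}$ is left invariant under the subgroup of $G$ that preserves $F$ and acts by positive scalars on its graded pieces. So are its right derivatives. The part of $G$ over $\overline D$ is compact modulo this subgroup. ∎

Let $\mathcal L_q$ be the complex of smooth forms $\omega$ on $M$ with $\omega,d\omega\in L^q$. We use the following theorem.

**Zucker's theorem** [Z, Theorem 1 and §3.1]. *For sufficiently large finite $q$, the sheafification of $\mathcal L_q$ on $\widehat M$ is a fine resolution of the constant sheaf. In particular $H^*(\mathcal L_q)\cong H^*(\widehat M)$.*

Fix such a $q\ge2$. Special forms are bounded and $M$ has finite volume, so $\mathcal S$ is a subcomplex of this resolution. Hence inclusion induces an injection
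$$H^*(\mathcal S_n)\hookrightarrow H^*(\mathcal L_q)\tag{3}$$
whose image is the $\chi$-isotypic part.

For a composition $\mathbf n=(n_1,\dots,n_r)$ of $n$, let $\omega_{\mathbf n}$ be the boundary value at the standard flag of that type. Let $\mathcal E_{\mathbf n}$ be the complex of forms on $\prod X_{n_i}$ that are fixed by the twisted action of $\prod\Gamma_{n_i}$ and have compact support modulo that group. Thus $\mathcal E_n$ computes $H_c^*(\Gamma_n\backslash X_n;\chi)$.

Let $\mathcal S_n^{\le r}$ consist of the forms whose boundary values vanish at all flags of length greater than $r$. In particular $\mathcal S_n^{\le1}=\mathcal E_n$.

**Lemma 2.3.** *Boundary values give an isomorphism $\mathcal S_n^{\le r}/\mathcal S_n^{\le r-1}\cong\bigoplus_{\mathbf n}\mathcal E_{\mathbf n}$, where $\mathbf n$ runs over the compositions of length $r$.*

*Proof.* The group $\Gamma_n$ is transitive on flags of type $\mathbf n$, and the stabilizer surjects onto $\prod\Gamma_{n_i}$. A form in $\mathcal S_n^{\le r}$ vanishes near all faces of longer flags. So the map is well defined and injective.

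An element of the target is a compactly supported form on the union of the length $r$ strata of $\widehat M$. Write it as a finite sum of forms $\beta$ supported in balls $D$ as in (2). Extend each as $\pi_F^*\beta\cdot\prod_j\psi(y_j)$, add the extensions, and project to the $\chi$-isotypic part. This gives a preimage, since (2) meets no other stratum of length at least $r$. ∎

### 2.3. Invariant forms are basic

**Lemma 2.4.** *We have $I_n\subset\mathcal C_n$, with boundary values given by the iterated coproduct of $I$. The map $I_n\to H^*(\mathcal C_n)$ is injective.*

*Proof.* By equivariance it suffices to use the standard chart. The upper triangular group with positive diagonal, modulo scalars, acts simply transitively on $X_n$. So $\omega\in I_n$ is a constant coefficient polynomial in its Maurer–Cartan forms
$$dy_j/y_j,\qquad\theta_{ik}=y_i\cdots y_{k-1}\,(u^{-1}du)_{ik}\quad(i<k).$$

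Say that $\theta_{ik}$ *crosses* $j$ if $i\le j<k$. The sum of the monomials of $\omega$ with no factor crossing $j$ is determined by restriction to block diagonal matrices of type $(j,n-j)$. By (I2), this sum is the pullback of $\Delta_{j,n-j}\omega$ from $X_j\times X_{n-j}$. In particular it does not involve $dy_j/y_j$.

Every monomial containing $dy_j/y_j$ therefore contains a factor divisible by $y_j$. Since this holds for all $j$, the form $\omega$ is smooth on the chart. A monomial with a factor crossing $j$ is a smooth multiple of $y_j$ or of $dy_j$, so it pulls back to zero on $y_j=0$. Hence $\omega_{(j,n-j)}=\Delta_{j,n-j}\omega$. Iterating gives the other boundary values.

Suppose $\omega=d\beta$ with $\beta\in\mathcal C_n$. The Hodge dual $*\omega$ is $G$-invariant, so it lies in $I_n^1\oplus I_n^{\det}$ and is closed and basic. Stokes' theorem gives
$$\int_M\omega\wedge*\omega=\int_{\partial(\Gamma'\backslash\overline X_n)}\beta\wedge*\omega.$$
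On each boundary face the last integrand is pulled back from a manifold of smaller dimension, so it vanishes. Thus $\omega=0$. ∎

## 3. Integration over sharblies

We recall the complex of [AMP]. The space $\mathrm{Sh}_n$ is spanned by symbols $x=[v_1,\dots,v_m]$ of degree $|x|=m$, with $v_i\in(\mathbb Z^n\setminus0)/\pm1$. A symbol is antisymmetric in its entries, and is zero unless they span $\mathbb Q^n$. The differential is
$$\partial x=\sum_i(-1)^i[v_1,\dots,\hat v_i,\dots,v_m].$$
This is a flat $\mathbb R\Gamma_n$-resolution of $\mathrm{St}_n$, placed in degree $n$. The augmentation sends a basis to its apartment class [LS, AMP].

Put $B_n=(\mathrm{Sh}_n\otimes\chi)_{\Gamma_n}$. By [AMP], $B=\bigoplus_nB_n$ is a dg bialgebra with homology $H^\chi$. The product is block sum. The reduced coproduct is
$$\bar\Delta x=\sum_U\operatorname{sgn}(U)\,x'_U\otimes x''_U.$$
Here $U$ runs over the nonzero proper subspaces spanned by some of the $v_i$. The symbol $x'_U$ lists the vectors in $U$, the symbol $x''_U$ lists the others modulo $U$, and $\operatorname{sgn}(U)$ is the shuffle sign. One moves $U$ to standard position by an element of $\Gamma_n$.

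Let $K$ be the cobar construction of $B$. It is the free algebra on symbols $\langle x\rangle$ of degree $|x|-1$, linear in $x\in\bigoplus_{n\ge1}B_n$. Its differential is the derivation given by
$$\delta\langle x\rangle=-\langle\partial x\rangle+\sum_U\operatorname{sgn}(U)(-1)^{|x'_U|}\langle x'_U\rangle\langle x''_U\rangle.\tag{4}$$
Write $K_n$ for its rank $n$ part.

Let $\Pi_m$ be the permutohedral compactification of $\mathbb R_{>0}^m/\mathbb R_{>0}$, with homogeneous coordinates $s_1,\dots,s_m$. It has a chart $[0,\infty)^{m-1}$ for each ordering of the indices. For the standard ordering the coordinates are $r_h=s_{h+1}/s_h$. Its facets are the products $\Pi_S\times\Pi_{S^c}$ for nonempty proper $S\subset\{1,\dots,m\}$. On such a facet, the coordinates in $S^c$ become negligible compared with those in $S$.

Orient $\Pi_m$ so that the scaling direction, followed by its orientation, gives the standard orientation of $\mathbb R^m_{>0}$. The outward normal to the facet $S$ is the direction that scales up the coordinates in $S$. This gives
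$$\partial\Pi_m=\sum_S\operatorname{sgn}(S,S^c)(-1)^{|S|}\,\Pi_S\times\Pi_{S^c}.\tag{5}$$

For a spanning tuple $v=(v_1,\dots,v_m)$ of rational vectors, define
$$f_v(s)=\Big[\sum_js_j^2\,v_jv_j^{\mathsf T}\Big]\in X_n.$$

**Lemma 3.1.** *The map $f_v$ extends smoothly to $\Pi_m\to\overline X_n$. Suppose the $v_j$ are nonzero, and for a facet $S$ let $U$ be the span of $v_S=(v_j)_{j\in S}$.*

1. *If $U=\mathbb Q^n$, then on this facet $f_v$ is the projection to $\Pi_S$ followed by $f_{v_S}$.*
2. *Otherwise the facet maps into the closed face of the flag $0\subset U\subset\mathbb Q^n$. Its composite with the projection of that face is $f_{v_S}\times f_{\bar v_{S^c}}$, where the bar denotes reduction modulo $U$.*

*Proof.* Use the chart of the standard ordering. Let $j_1<\dots<j_n$ be the indices at which the span of $v_1,\dots,v_j$ increases. Use the chart of $\overline X_n$ given by the basis $e_i=v_{j_i}$.

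For $i\le k$, let $M_{ik}$ be the minor of $Q=\sum s_j^2v_jv_j^{\mathsf T}$ with rows $\{i,k+1,\dots,n\}$ and columns $\{k,\dots,n\}$. Then
$$M_{kk}=a_k^2\cdots a_n^2,\qquad M_{ik}=u_{ik}M_{kk}.$$
By Cauchy–Binet, $M_{ik}$ is a linear combination of monomials $(s_{h_k}\cdots s_{h_n})^2$, where $h_k<\dots<h_n$ and the $v_{h_l}$ are independent modulo $\langle e_1,\dots,e_{k-1}\rangle$. Independence forces $h_l\ge j_l$ for all $l$. So $M_{ik}/(s_{j_k}\cdots s_{j_n})^2$ is a polynomial in the $r_h$. For $i=k$, it has nonnegative coefficients and constant term $1$.

It follows that $u_{ik}$ is smooth, and that $y_k$ is a positive smooth multiple of $r_{j_k}\cdots r_{j_{k+1}-1}$. This proves smoothness and shows which face contains the image of each facet.

The formulas can be checked on the interior of the facet. Write $Q=Q^S+Q^{S^c}$ and scale the second summand to zero. Statement 1 is immediate. In statement 2, the projection of $Q$ consists of its lower right block and the Schur complement of that block. The lower right block is $\sum_{j\notin S}s_j^2\bar v_j\bar v_j^{\mathsf T}$. The Schur complement is $Q^S$ plus the Schur complement for $Q^{S^c}$, and it tends to $Q^S$. ∎

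For $\omega\in\mathcal C_n$ and sharblies $x_i$ of ranks $n_i$ adding up to $n$, set
$$\int_{\langle x_1\rangle\cdots\langle x_r\rangle}\omega=\int_{\Pi_{|x_1|}\times\dots\times\Pi_{|x_r|}}(f_{x_1}\times\dots\times f_{x_r})^*\omega_{\mathbf n}.$$
This respects antisymmetry, sign changes of vectors, and the twisted actions of the $\Gamma_{n_i}$. So it defines a map $\mathcal C_n\to K_n^\vee$.

**Lemma 3.2.** *For $\kappa\in K_n$ we have $\int_\kappa d\omega=\int_{\delta\kappa}\omega$.*

*Proof.* For $\kappa=\langle x\rangle$, apply Stokes' theorem with (5) and Lemma 3.1.

If $v_S$ spans $\mathbb Q^n$, the map on the facet factors through a space of smaller dimension unless $S^c=\{i\}$. In that case the sign is $(-1)^{m-i}(-1)^{m-1}=-(-1)^i$. These facets contribute $-\langle\partial x\rangle$.

Suppose $v_S$ spans a proper subspace $U$. If $v_j\in U$ for some $j\notin S$, then $|S^c|\ge2$ and $f_{\bar v_{S^c}}$ is independent of $s_j$. So the integral vanishes. The remaining facets have $S=\{j:v_j\in U\}$ and contribute the sum in (4).

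For a longer word, apply the same argument to each factor, using the Leibniz rule for the boundary of a product. ∎

**Proposition 3.3.** *Integration induces an isomorphism from $H^*(\mathcal E_n)[-1]$ to the rank $n$ part of $A^\chi$. The map $\mathcal C_n\to K_n^\vee$ is a quasi-isomorphism.*

*Proof.* The case $n=1$ is immediate. For $n\ge2$, let $\mathcal E$ be the complex of all forms on $\overline X_n$ that vanish near the boundary. It computes $H^*(\overline X_n,\partial\overline X_n)$.

By [BS], $\overline X_n$ is contractible. Its closed codimension one faces cover the boundary, their nonempty intersections are contractible, and the nerve of this cover is the Tits building. So the relative homology is $\mathrm{St}_n$, in degree $n-1$.

For a basis $v$, Lemma 3.1 shows that $f_v$ induces on nerves the inclusion of the apartment of $v$. Thus $f_v$ represents the apartment class, up to a sign depending only on $n$. Integration is therefore an equivariant quasi-isomorphism $\mathcal E[-1]\to\mathrm{Sh}_n^\vee$.

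Both complexes are bounded below and consist of $\Gamma_n$-acyclic modules, also after twisting by $\chi$. For $\mathcal E$ this follows from a partition of unity $\sum_\gamma\gamma h=1$ for the proper action. For $\mathrm{Sh}_n^\vee$ it holds because the dual of a flat module is injective. Taking invariants proves the first assertion.

Filter $K_n^\vee$ by the subcomplexes of functionals that vanish on words of length greater than $r$. The map $\mathcal S_n\to K_n^\vee$ preserves the finite filtrations. By Lemma 2.3, the first assertion and the Künneth theorem, it is a quasi-isomorphism on each graded piece. Now apply Lemma 2.1. ∎

A closed form $\omega\in\mathcal C_n$ whose boundary values vanish at all flags of length at least two defines a cocycle $x\mapsto\int_{\langle x\rangle}\omega$, and hence a class $[\omega]\in A^\chi$. By (I1), (I2) and Lemma 2.4, this applies to $I_{n_0}$ and to $\Omega$. The resulting classes are those of [Br, BCGP, BHP]: those classes are given by integration over Voronoi cells, which may be subdivided into simplices.

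## 4. Hecke operators

### 4.1. The Hecke algebra

Consider lattices $L\subset\mathbb Q^n$ with $L[1/p]=\mathbb Z[1/p]^n$. The spherical Hecke algebra $\mathcal H_n$ consists of the finitely supported $\Gamma_n$-invariant complex functions $c$ on these lattices. It acts on the complexifications of $\mathcal C_n$ and $\mathcal S_n^{\le r}$ by
$$c\cdot\omega=\sum_{L=g\mathbb Z^n}c(L)\,g\cdot\omega.$$

Let $\rho_i=(n+1)/2-i$. Write $p^{\ell_i(L)}\mathbb Z$ for the $i$th graded piece of $L$ along the standard complete flag. The Satake transform is
$$\hat c(z)=\sum_Lc(L)\prod_i(p^{-\rho_i}z_i)^{\ell_i(L)}.\tag{6}$$

For $\lambda=(\lambda_1\ge\dots\ge\lambda_n)\in\mathbb Z^n$, let $c_\lambda$ be the indicator function of the orbit of $\bigoplus_ip^{\lambda_i}\mathbb Z$. Let $d_\lambda$ be the size of this orbit, and put $T_\lambda=c_\lambda/d_\lambda$. We use three standard facts [Ma].

* **(H1)** The transform (6) is an isomorphism onto $\mathbb C[z_1^{\pm1},\dots,z_n^{\pm1}]^{S_n}$. The monomial symmetric function $m_\mu$ is a linear combination of the $\hat c_\lambda$ with $\lambda\le\mu$ in the dominance order.
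* **(H2)** There is a constant $C=C(n,p)$ with $d_\lambda\le Cp^{2\langle\lambda,\rho\rangle}$.
* **(H3)** There is a probability measure on the torus $|z_1|=\dots=|z_n|=1$ for which $\sum_L|c(L)|^2=\int|\hat c|^2$ for all $c$.

A character of $\mathcal H_n$ is evaluation at a point $z$, whose coordinates are its Satake parameters. Scalars $p^k$ act trivially on forms, so every character occurring below has $z_1\cdots z_n=1$.

For the rest of this section $n\ge2$. The notation $\lambda\to\infty$ means that $\lambda$ leaves every finite set, subject to $\sum_i\lambda_i=0$.

**Lemma 4.1.** *Every character occurring in $I_n$ or in $H^*(\mathcal S_n/\mathcal E_n)$ is split.*

*Proof.* On $I_n$, the element $c$ acts by $\sum_Lc(L)$. This is evaluation at $z_i=p^{\rho_i}$, which is split because $\rho_1+\dots+\rho_a=a(n-a)/2$.

By Lemma 2.3, it remains to consider $H^*(\mathcal E_{\mathbf n})$ for compositions of length $r\ge2$. Every lattice is $g\mathbb Z^n$ with $g$ upper triangular, and the unipotent radical acts trivially on boundary values. So $c$ acts on $\mathcal E_{\mathbf n}$ through the element $c^{\mathbf n}\in\bigotimes_i\mathcal H_{n_i}$ given by
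$$c^{\mathbf n}(L_1,\dots,L_r)=\sum_{\operatorname{gr}L=(L_1,\dots,L_r)}c(L).$$
Every character that occurs is thus the pullback of a character of $\bigotimes_i\mathcal H_{n_i}$ that occurs.

Use the variables $x_i=p^{-\rho_i}z_i$, and the corresponding variables for each block. By (6), pulling back a character concatenates the $x$-coordinates of the blocks. The scalar $p$ in the first block acts trivially on $X_{n_1}$, so $x_1\cdots x_{n_1}=1$. Hence $z_1\cdots z_{n_1}=p^{n_1(n-n_1)/2}$. ∎

**Lemma 4.2.** *Let $\theta$ be a character with $z_1\cdots z_n=1$. If $\theta(T_\lambda)\to0$ as $\lambda\to\infty$, then $\theta$ is not split.*

*Proof.* Fix $0<a<n$. Let $\nu$ have $a$ entries equal to $n-a$, followed by $n-a$ entries equal to $-a$. Then $\langle\nu,\rho\rangle=na(n-a)/2$.

By (H1), write $m_{k\nu}=\sum_{\lambda\le k\nu}b_\lambda\hat c_\lambda$ for $k\ge1$. On the compact torus $|m_{k\nu}|\le\binom na$. So (H3) gives $\sum|b_\lambda|^2d_\lambda\le\binom na^2$. By Cauchy–Schwarz and (H2),
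$$p^{-2k\langle\nu,\rho\rangle}|m_{k\nu}(z)|^2\le C\binom na^2\sum_{\lambda\le k\nu}p^{-2\langle k\nu-\lambda,\rho\rangle}|\theta(T_\lambda)|^2.$$

Write $k\nu-\lambda=\sum_ih_i\alpha_i$, where the $\alpha_i$ are the simple roots and the $h_i$ are nonnegative integers. The weight in the last sum is $p^{-2\sum h_i}$, which is summable over $h$. The numbers $\theta(T_\lambda)$ are bounded, and for fixed $h$ they tend to zero as $k\to\infty$. By dominated convergence, the right side tends to zero. Therefore
$$\sum_{|S|=a}w_S^k\longrightarrow0,\qquad\text{where }w_S=\Big(p^{-a(n-a)/2}\prod_{i\in S}z_i\Big)^n.$$

The rational function $\sum_S(1-w_S\tau)^{-1}$ thus has Taylor coefficients tending to zero. So it has no pole at $\tau=1$, and no $w_S$ equals $1$. ∎

### 4.2. Equidistribution in cohomology

We use the following case of the equidistribution of Hecke points.

**Theorem of Clozel–Oh–Ullmo** [COU, Theorem 1.1]. *For $f\in L^2(\mathrm{SL}_n(\mathbb Z)\backslash G)$, the averaging Hecke operators attached to $g\in\mathrm{SL}_n(\mathbb Q)$, applied to $f$, converge in $L^2$ to the mean of $f$ as the degree of $g$ tends to infinity.*

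**Lemma 4.3.** *As $\lambda\to\infty$, the operators $T_\lambda$ on $H^*(\mathcal C_n)$ converge to a projector $E$ with image $I_n$.*

*Proof.* By Lemma 2.1, each class has a closed representative $\omega\in\mathcal S_n$. The operator $T_\lambda$ acts on the components of $\Phi_\omega$ as the averaging Hecke operator of $\operatorname{diag}(p^{-\lambda_i})\in\mathrm{SL}_n(\mathbb Q)$. So $T_\lambda\omega$ converges in $L^2$ to a $G$-invariant form $\bar\omega$. This form transforms by $\chi$ under $\Gamma_n$, so $\bar\omega\in I_n$.

The operators $T_\lambda$ commute with right derivatives and do not increase supremum norms. By Lemma 2.2, the convergence also holds in $L^q$. By Lemma 2.2 and Arzelà–Ascoli, it holds in the $C^\infty$ topology on compact sets.

Give $\mathcal L_q$ the seminorms $\|\omega\|_q$, $\|d\omega\|_q$ and the local $C^k$ seminorms. It is a complex of Fréchet spaces with finite-dimensional cohomology. By the open mapping theorem, the exact forms are a closed subspace. Hence $[T_\lambda\omega]\to[\bar\omega]$ in $H^*(\mathcal L_q)$, with its usual finite-dimensional topology.

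By (3), the operators $T_\lambda$ on $H^*(\mathcal S_n)=H^*(\mathcal C_n)$ therefore converge to an operator $E$ of rank at most $\dim I_n$. On the other hand, every $T_\lambda$ fixes $I_n\subset\mathcal C_n$ pointwise, and $I_n$ injects into $H^*(\mathcal C_n)$ by Lemma 2.4. So $E$ is a projector onto $I_n$. ∎

**Proposition 4.4.** *The natural map $I_n\oplus V_n\to H^*(\mathcal C_n)$ is an isomorphism.*

*Proof.* The projector $E$ commutes with $\mathcal H_n$, so $H^*(\mathcal C_n)=I_n\oplus\ker E$ as Hecke modules. If a character $\theta$ occurs in $\ker E$, applying $T_\lambda$ to an eigenvector shows that $\theta(T_\lambda)\to0$. By Lemma 4.2, $\theta$ is nonsplit. The character on $I_n$ is split. So $\ker E$ is exactly the nonsplit part of $H^*(\mathcal C_n)$.

By Lemma 4.1 and the long exact sequence of $\mathcal E_n\subset\mathcal S_n$, the map $H^*(\mathcal E_n)\to H^*(\mathcal S_n)$ is an isomorphism on nonsplit parts. The nonsplit part of $H^*(\mathcal E_n)$ is $V_n$. ∎

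For $n=1$ the proposition holds trivially, with $V_1=0$.

## 5. Proofs of the main results

### Proof of Theorem A

**Step 1: formality.** Represent $V_n$ by a graded space of closed forms in $\mathcal E_n$, and put $J_n=I_n\oplus V_n\subset\mathcal C_n$. Make $J=\mathbb R\oplus\bigoplus_{n\ge1}J_n$ a coalgebra by using the coproduct of $I$ and declaring $V$ primitive. By Lemma 2.4, the boundary values of a form in $J_n$ are its iterated coproducts.

Let $R=J^\vee$ be the dual algebra, with product $(rs)(\omega)=\sum r(\omega')s(\omega'')$ and zero differential. Define
$$\Psi:K\to R,\qquad\Psi(\kappa)(\omega)=\int_\kappa\omega.$$
It is an algebra map by Fubini's theorem and a chain map by Lemma 3.2. It is a quasi-isomorphism by Propositions 3.3 and 4.4.

The coalgebra $B$ is connected for the rank grading, so the unit $B\to\operatorname{Bar}(K)$ is a quasi-isomorphism. The bar construction also preserves quasi-isomorphisms [LV, §§2.2–2.3]. We obtain a quasi-isomorphism of dg coalgebras $B\to\operatorname{Bar}(R)$. Dualizing gives an algebra isomorphism
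$$H^*\big(T(J_+[-1])\big)\cong A^\chi.$$
Here the subscript $+$ denotes positive rank, and the differential is the derivation given by the reduced coproduct. Up to sign, a one-letter cocycle $\omega$ maps to the class $[\omega]$ of §3.

The dg algebra $T(J_+[-1])$ is the free product of $T(I_+[-1])$ and $T(V[-1])$, and the latter has zero differential. A free product of augmented dg algebras is a direct sum of alternating tensor products of their augmentation ideals. So the Künneth theorem gives
$$A^\chi\cong A_0*T(V[-1]),\qquad A_0=H^*\big(T(I_+[-1])\big)=\operatorname{Ext}_P(\mathbb R,\mathbb R),\tag{7}$$
where $P=I^\vee$.

**Step 2: the algebra $A_0$.** Let $r_{n,S}\in P$ be the basis dual to the basis in (I1). By (I2), the product $r_{a,S}\,r_{b,S'}$ is zero if $S$ and $S'$ meet. Otherwise it is $r_{a+b,S\cup S'}$ times the shuffle sign.

Thus $\sigma=r_{n_0,\varnothing}$ is central, has even degree, and is not a zero divisor. The quotient $\bar P=P/(\sigma)$ has a basis consisting of $1$ and the $r_{n,S}$ with $S\ne\varnothing$ and $n=2\max S+n_0$. The product of two such elements has rank greater than $2\max(S\cup S')+n_0$, so it vanishes in $\bar P$. Hence $\bar P=\mathbb R\oplus\Omega^\vee$ has square-zero augmentation ideal, and
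$$\operatorname{Ext}_{\bar P}(\mathbb R,\mathbb R)=T(\Omega[-1]).$$

Consider the change of rings spectral sequence
$$E_2^{i,j}=\operatorname{Ext}^i_{\bar P}\big(\mathbb R,\operatorname{Ext}^j_P(\bar P,\mathbb R)\big)\Longrightarrow\operatorname{Ext}_P^{i+j}(\mathbb R,\mathbb R).$$
It is a spectral sequence of $T(\Omega[-1])$-modules. The resolution $0\to P\xrightarrow{\sigma}P\to\bar P\to0$ shows that $E_2$ is free on two generators, in positions $(0,0)$ and $(0,1)$. The second generator has rank $n_0\le2$, whereas $E_2^{2,0}$ lies in ranks at least $6$. So the spectral sequence degenerates, and $A_0$ is a free $T(\Omega[-1])$-module with basis $1,\varepsilon$.

Let $e\in I_{n_0}$ be the form representing $\varepsilon$. The basis form with $S=\varnothing$ in rank $2n_0$ has reduced coproduct $e\otimes e$. So $\varepsilon^2=0$.

Let $\omega\in\Omega$ be the basis form attached to $S$, of rank $n$. The basis form attached to $S$ in rank $n+n_0$ has reduced coproduct $e\otimes\omega+\omega\otimes e$, because the factor containing $\max S$ must have rank at least $n$. Its differential in $T(I_+[-1])$ is, up to sign, the graded commutator of the letters $e$ and $\omega$. So $[\varepsilon,\omega]=0$.

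Therefore $A_0=\Lambda[\varepsilon]\otimes T(\Omega[-1])$. Together with (7), this proves the presentation.

**Step 3: the Hopf structure.** The class $\varepsilon$ is primitive because it has the least positive rank. A form $\omega\in\Omega$ vanishes on block diagonal matrices. Its integral over a product of two sharblies of positive rank is therefore zero, so $[\omega]$ is primitive.

By Milnor–Moore [MM], the connected cocommutative Hopf algebra $A^\chi$ is generated by its primitives. So each element $v$ of a homogeneous basis of $V[-1]$ is congruent, modulo $(A_+^\chi)^2$, to a primitive $v'$ of the same bidegree.

By (7), there is an algebra endomorphism of $A^\chi$ that fixes $A_0$ and sends each $v$ to $v'$. It is the identity on indecomposables, so it is surjective. Each rank is finite-dimensional, so it is bijective. Thus $A^\chi$ has the stated presentation on primitive generators. This identifies it, as a Hopf algebra, with the stated enveloping algebra. ∎

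### Proof of Corollary B

By Theorem A, $T(\Omega^\chi[-1])$ embeds in $A^\chi$. For $\chi=\det$ this proves statement 3. For $\chi=1$ it proves statement 2, because [BCGP] and [PP] identify $W_0H_c^*(\mathcal A)$ with the Hopf subalgebra $(H^1/(t_1))^\vee$ of $A^1$.

For statement 1, let $\mathfrak g$ be the Lie algebra of primitives of $A^\chi$. The primitives of $(H^\chi/(t_{n_0}))^\vee$ are the elements of $\mathfrak g$ that vanish on $t_{n_0}$. They form the kernel $\mathfrak h$ of the projection $\mathfrak g\to\mathbb R\varepsilon$.

Let $V'$ be a copy of $V[-1]$ shifted by the bidegree of $\varepsilon$, and put
$$\mathfrak f=\mathbb L\big(\Omega[-1]\oplus V[-1]\oplus V'\big).$$
There is an odd derivation of $\mathfrak f$ that maps $V[-1]$ identically to $V'$ and kills $\Omega[-1]$ and $V'$. Its square is zero, so it defines a semidirect product $\mathbb R\varepsilon\ltimes\mathfrak f$.

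Eliminating the generators $V'=[\varepsilon,V[-1]]$ gives exactly the presentation of $\mathfrak g$ in Theorem A. Indeed, the relation $[\varepsilon,[\varepsilon,v]]=0$ follows from $[\varepsilon,\varepsilon]=0$. Hence $\mathfrak h\cong\mathfrak f$ is free.

The Lie algebra $\mathfrak h$ is defined over $\mathbb Q$. Choose a bigraded complement $W$ to the commutators in $\mathfrak h_{\mathbb Q}$. The map $\mathbb L(W)\to\mathfrak h_{\mathbb Q}$ becomes an isomorphism over $\mathbb R$, so it is an isomorphism. By Milnor–Moore, the rational dual of $H^\chi/(t_{n_0})$ is $T(W)$ with $W$ primitive. Its dual is a shuffle Hopf algebra. ∎

## 6. The remaining generators

This section is not needed for Theorem A or Corollary B. It uses three further published results.

* Every Hecke eigensystem in $H^*(\mathrm{SL}_n(\mathbb Z);\mathbb C)$ occurs in a representation parabolically induced from cuspidal automorphic representations $\pi_i$ of groups $\mathrm{GL}_{n_i}$. The $\pi_i$ are unramified at all primes, and their infinitesimal characters have union $\{\rho_1,\dots,\rho_n\}$ [F1, FS].
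* The only level one algebraic cuspidal representation of any $\mathrm{PGL}_m$ with motivic weight at most $10$ is the trivial representation of $\mathrm{PGL}_1$ [CL, Theorem F].
* For $n>10$, the Euler characteristic of $H^*(\Gamma_n;\chi)$ is zero for both characters $\chi$ [Ho].

The use of the first two to restrict cuspidal supports is due to Grbac–Grobner; see the account in [De].

**Proposition 6.1.** *We have $V_n^\chi=0$ for $n\le11$. Put $c(x)=1+x+x^2$ if $\chi=1$ and $c(x)=1+x^2$ if $\chi=\det$. Then*
$$\sum_{n,m}(-1)^m\dim\big(V_n^\chi[-1]\big)^m\,x^n=-\frac{c(x)\,x^{12}}{1-x^{12}}.$$
*In particular, $\varepsilon$ and $\Omega^\chi[-1]$ generate $A^\chi$ through rank $11$ but not in rank $12$, and $V^\chi$ is infinite-dimensional.*

*Proof.* Let $n\le11$. After twisting by a power of $|\det|$, each $\pi_i$ above is a level one algebraic representation of $\mathrm{PGL}_{n_i}$ with motivic weight at most $n-1\le10$. So all $n_i=1$, and the Satake parameters are the $p^{\rho_i}$. By Poincaré duality the same holds with compact supports. This character is split, so $V_n=0$.

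For a bigraded space $W$, let $e_W(x)$ be the generating series of its Euler characteristics by rank. In ranks greater than $2+n_0$, the Euler characteristic of $\Omega$ is zero, since adding or removing the factor $\omega^5$ reverses parity. The one element of $\Omega[-1]$ in rank $2+n_0$ has even degree. Thus
$$e_{A_0}=\frac{1-x^{n_0}}{1-x^{n_0+2}}=\frac1{c(x)}.$$

By Theorem A, $e_{A^\chi}$ agrees with this series through $x^{11}$. By [Ho] and Borel–Serre duality, it has no terms beyond $x^{10}$. Hence $e_{A^\chi}=(1-x^{12})/c(x)$. Finally, (7) gives
$$\frac1{e_{A^\chi}}=\frac1{e_{A_0}}-e_{V[-1]},$$
which is the stated formula. ∎
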